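\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[KAM rigidity of affine abelian actions]{KAM rigidity of affine abelian actions on tori with arbitrary linear part}
\author{Claude}
\date{Autonomous unpublished manuscript}

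\begin{document}

\begin{abstract}
Fix any linear action of $\ZZ^k$ on the torus $\TT^d$. We prove that either every affine action with this linear part has a degenerate factor of rank at most one, or almost every such action is KAM rigid. For parabolic actions of $\ZZ^2$ with a generator of step $2$, this dichotomy is due to Damjanovi\'c, Fayad and Saprykina. We settle the case of higher step, and we also allow any rank and any mixture of elliptic, parabolic and hyperbolic behavior. In higher step the linearized problem need not be tame: we give an example on $\TT^9$ for which the conjugacy admits no estimate with a fixed loss of derivatives. Rigidity survives because the generators, used together, always lose a factor strictly smaller than $2$ in regularity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Various affine actions}
An affine action of $\ZZ^k$ on $\TT^d=\RR^d/\ZZ^d$ has the form
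\[
\rho(n)x=A^nx+\alpha(n),\qquad n\in\ZZ^k,
\]
where the linear part $n\mapsto A^n$ is a homomorphism into $GL(d,\ZZ)$. There are three basic families.
\begin{itemize}
\item Elliptic examples, where $A$ is trivial and $\rho$ acts by translations.
\item Partially hyperbolic examples, where some $A^n$ is ergodic.
\item Parabolic examples, where every $A^n$ is unipotent. A unipotent matrix $U$ has \emph{step} $S$ if $S$ is the least integer with $(U-I)^S=0$.
\end{itemize}
A general action is built from pieces of all three kinds. The local rigidity problem asks when a small smooth perturbation of $\rho$ is smoothly conjugate to $\rho$. When the translation part can be varied, one must fix the rotation vector of the perturbation, and the resulting property is called KAM rigidity.

For Diophantine translations this is the classical theory of Arnold, Moser and Herman. Moser \cite{M} treated commuting rotations that are only simultaneously Diophantine. Damjanovi\'c and Katok \cite{DK} proved local rigidity for actions by automorphisms without rank one factors, and Damjanovi\'c and Fayad \cite{DF} studied extensions of these by translations.

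The parabolic case was taken up by Damjanovi\'c, Fayad and Saprykina \cite{DFS}. For a pair of commuting unipotent matrices, \emph{one of which has step $2$}, they proved a dichotomy. Either every affine action with this linear part has a rank one factor that is the identity or is genuinely parabolic, or almost every one is KAM rigid under volume preserving perturbations. Their proof relies on the step $2$ generator, and it leaves open what happens in higher step.

The works just mentioned rest on tame estimates for the linearized equation, that is, on estimates with a fixed loss of derivatives. For parabolic maps such estimates can fail. Tanis and Wang \cite{TW} showed that the cohomological equation of a root unipotent map on certain higher rank simple Lie groups requires about $2s$ derivatives of the data to control $s$ derivatives of the solution, and that this is sharp for $SL(n,\RR)$. They also found a way around the loss. Each generator gives poor estimates only in a special direction, so the common solution of a cocycle equation can be estimated by using each generator where it is good. Wang \cite{W} later obtained local rigidity for parabolic actions on semisimple homogeneous spaces.

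In this paper we carry that idea to the torus and prove the dichotomy for every linear part and every $k$, see Theorems \ref{th:dich} and \ref{th:kam}. We need no volume preservation. The statement contains the smooth conjugacy theorems of \cite{DK} and \cite{DFS}.

On the torus, combining the generators does not restore tameness. Theorem \ref{th:lower} gives a step $4$ action, on the rigid side of the dichotomy, that loses a factor of at least $3/2$. So the higher step problem has a positive answer for smooth conjugacy, and a negative answer if one also asks for a fixed loss of derivatives. What the generators do achieve together is a factor $\theta<2$, see Theorem \ref{th:cocycle}. This is the range in which a Newton scheme still converges, as {\L}ojasiewicz and Zehnder \cite{LZ} observed for the inverse function theorem.

We close with some comments on the proofs. As in \cite{KK, DK, DFS}, the cocycle equation is solved by summing Fourier coefficients along orbits of the dual action. The estimate at a frequency $m$ is governed by the smallest frequency that one must meet on a path from $m$ to infinity in its orbit. Along a single unipotent generator this can be as small as $|m|^{1/2}$. Lemma \ref{le:one} shows that it then happens for a rigid reason: the orbit polynomial is close to a power of a quadratic. Lemma \ref{le:main} shows that this cannot obstruct all paths, unless the action has a degenerate factor. We never construct a splitting of the cocycle complex. Polynomial bounds for the error at low frequencies are enough. The lower bound is proved, as in \cite{TW}, with an explicit family of test functions depending on a large parameter.

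\section{Background, definitions, and statement of results}

\subsection{Preliminaries on cocycles}
Let $\be_1,\dots,\be_k$ be the standard generators of $\ZZ^k$, and write $A_i=A^{\be_i}$ and $\rho_i=\rho(\be_i)$. The translation part of an affine action satisfies $\alpha(n+n')=A^n\alpha(n')+\alpha(n)$, and hence
\begin{equation}\label{eq:comm}
(A^n-I)\alpha(n')=(A^{n'}-I)\alpha(n).
\end{equation}
The translation parts form a closed subgroup $\mathcal T$ of $(\TT^d)^k$, which we equip with Haar measure. Its identity component $\mathcal T^0$ is the image of the space $\mathcal Z$ of $\RR^d$-valued solutions of the same identity.

We write $\norm{\cdot}_s$ for the $C^s$ norm, where $s$ is an integer. For $h:\TT^d\to\RR^d$ and a tuple $f=(f_1,\dots,f_k)$ of such maps, set
\[
\cL_ih=h\circ\rho_i-A_ih,\qquad (\cK f)_{ij}=\cL_jf_i-\cL_if_j .
\]
The tuple $f$ is a \emph{cocycle} if $\cK f=0$.

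The dual action on $\ZZ^d$ is $n\cdot m=B^nm$, where $B^n={}^tA^{-n}$. Let $S_m$ be the stabilizer of $m$, and let $\rk(m)$ be the rank of $\ZZ^k/S_m$. On $S_m$ the map $n\mapsto\langle m,\alpha(n)\rangle$ is a homomorphism, so
\[
\chi_m(n)=\exp\big(2\pi\sqrt{-1}\langle m,\alpha(n)\rangle\big)
\]
is a character of $S_m$. By \eqref{eq:comm} it depends only on the orbit of $m$. Fourier coefficients transform by
\begin{equation}\label{eq:fourier}
\widehat{u\circ\rho(n)}(m)=\zeta\,\hat u(n\cdot m),
\end{equation}
where $\zeta=\zeta(n,m)$ has modulus one and equals $\chi_m(n)$ for $n\in S_m$.

The next three definitions adapt those of \cite{DFS} to general linear parts.

\begin{definition}
The linear part $A$ is \emph{locked} if there is $m\in\ZZ^d\setminus\{0\}$ with $\rk(m)\le1$ such that $\langle m,\alpha(n)\rangle=0$ for all $n\in S_m$ and all $\alpha\in\mathcal Z$. Otherwise $A$ is \emph{unlocked}.

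A \emph{degenerate factor} of $\rho$ is a quotient torus of positive dimension on which $\rho$ induces either a finite group, or a virtually cyclic group with infinite linear part.
\end{definition}

Let $\Lambda$ be the finite set of characters $\lambda:\ZZ^k\to\CC^*$ that occur as joint eigenvalues of $A$, together with the trivial character. Their values generate a finitely generated group. Let $q$ be the order of its torsion subgroup. We call $A$ \emph{neat} if $q=1$. Unipotent linear parts are neat.

\begin{definition}
The action $\rho$ is \emph{Diophantine} if there are $\gamma,\tau>0$ with the following property. For every $\lambda\in\Lambda$ and every $m\ne0$ with $\rk(m)\le1$, there is $n\in S_m\cap q\ZZ^k$ such that
\begin{equation}\label{eq:dioph}
|n|\le\gamma^{-1}|m|,\qquad |\chi_m(n)-\lambda(n)|\ge\gamma|m|^{-\tau}.
\end{equation}
\end{definition}

\begin{definition}
The action $\rho$ is \emph{KAM rigid} if there are $r_0$ and $\varepsilon>0$ for which the following holds. Let $F_i=\rho_i+f_i$, $1\le i\le k$, be commuting $C^\infty$ diffeomorphisms with $\norm f_{r_0}\le\varepsilon$. Suppose that they preserve a Borel probability measure $\mu$ with
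\begin{equation}\label{eq:mean}
\int f_i\,d\mu=0,\qquad 1\le i\le k.
\end{equation}
Then there is a $C^\infty$ diffeomorphism $H$ with $H\circ F_i=\rho_i\circ H$ for all $i$.
\end{definition}

Invariant measures always exist. Up to conjugation by a translation, \eqref{eq:mean} is necessary for a conjugacy $H=\Id+h$ close to the identity, since then $\int f_i\,d\mu=(A_i-I)\int h\,d\mu$.

\subsection{Main results}

\begin{theorem}\label{th:dich}
Let $k,d\ge1$, and let $A:\ZZ^k\to GL(d,\ZZ)$ be any homomorphism.
\begin{enumerate}
\item If $A$ is locked, then every affine action with linear part $A$ has a degenerate factor.
\item If $A$ is unlocked, then almost every affine action with linear part $A$ is Diophantine, has no degenerate factor, and is KAM rigid.
\end{enumerate}
\end{theorem}

The rigidity assertion comes from the following result.

\begin{theorem}\label{th:kam}
If $A$ is unlocked and $\rho$ is Diophantine, then $\rho$ is KAM rigid. The conjugacy satisfies $\norm{H-\Id}_1\le C\norm f_{r_0}^{1/2}$. If $\mu$ is Lebesgue measure, then $H$ preserves it.
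\end{theorem}

\begin{remark}
If $\rk(m)\ge2$ for all $m\neq0$, both hypotheses hold trivially. In that case $H^1(\ZZ^k,\RR^d)=0$, so \eqref{eq:mean} can be arranged by a small translation, and we recover the local rigidity theorem of \cite{DK}. Degenerate factors are the known source of non-rigidity, see \cite{DF, DFS}. We do not study perturbations of locked actions here.
\end{remark}

\subsection{Results for the cocycle equation}
Throughout the paper we fix
\[
\eta=\frac1{10d},\qquad\beta=\frac12+\eta,\qquad\theta=\frac1\beta<2 .
\]

\begin{theorem}\label{th:cocycle}
Suppose that $A$ is neat and unlocked and that $\rho$ is Diophantine. There is $\sigma_0$ such that, for every smooth cocycle $f$, the equations $\cL_ih=f_i-\hat f_i(0)$ have a unique smooth common solution of mean zero, and
\[
\norm h_s\le C_s\norm f_{\lceil\theta s\rceil+\sigma_0},\qquad s\ge0.
\]
\end{theorem}

The factor $\theta$ cannot be replaced by $1$, even in the nonlinear problem.

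\begin{theorem}\label{th:lower}
There is an unlocked unipotent $A:\ZZ^2\to SL(9,\ZZ)$, with $A^n$ of step $4$ for all $n\ne0$, such that every affine action $\rho$ with linear part $A$ has the following property. Let $r,s\geq0$ be integers with $3s>2r+1$, and let $\varepsilon,K>0$. Then there is a volume preserving action $F_i=\rho_i+f_i$, smoothly conjugate to $\rho$, with $\hat f_i(0)=0$ and $\norm f_r\le\varepsilon$, for which every smooth conjugacy of the form $H=\Id+h$ satisfies $\norm h_s\ge K$.
\end{theorem}

In particular, there is no $\sigma$ for which the $C^{r-\sigma}$ norm of the conjugacy is controlled by $\norm f_r$ for all large $r$. The same examples show that Theorem \ref{th:cocycle} is false with any $\theta<3/2$. We do not determine the optimal value.

In what follows, $C$ and $c$ are positive constants that depend only on $\rho$ and may change from line to line. Constants $C_s$ may also depend on $s$. An exponent written as $C$ never depends on $s$.

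\section{The dual action}

The restriction of $A$ to $q\ZZ^k$ is neat. It is unlocked if $A$ is, because a real valued homomorphism on $S_m$ that vanishes on a subgroup of finite index is zero. The Diophantine condition also passes to this restriction. \emph{In Sections 3 to 5 we assume that $A$ is neat and unlocked.}

Let $V_0\subset\RR^d$ be the largest invariant subspace on which all $B^n$ are unipotent. It is a rational subspace.

\subsection{Frequencies outside $V_0$}
Let $p_\nu$ be the projection of $\CC^d$ onto the generalized eigenspace of $B$ with joint eigenvalue $\nu$. Then
\begin{equation}\label{eq:comp}
|n\cdot m|\ge c(1+|n|)^{-d}\,|\nu(n)|\,|p_\nu m| .
\end{equation}
The next lemma is of a standard type, compare \cite{KK, DK}.

\begin{lemma}\label{le:hyp}
For every orbit in $\ZZ^d\setminus V_0$ there are generators $\be_i,\be_j$ such that every $m$ in the orbit satisfies
\begin{equation}\label{eq:hyp}
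|(x\be_i+y\be_j)\cdot m|\ge c\,e^{c(|x|+|y|)}|m|^{-C},\qquad x,y\in\ZZ .
\end{equation}
In particular $\rk(m)\ge2$.
\end{lemma}

\begin{proof}
Choose $\nu\ne1$ with $p_\nu m\ne0$. Then $p_{\nu'}m\neq0$ for every Galois conjugate $\nu'$ of $\nu$, and the same holds along the whole orbit. The entries of $p_{\nu'}m$ lie in a fixed number field, have bounded denominators, and have all conjugates $O(|m|)$. Hence $|p_{\nu'}m|\ge c|m|^{-C}$.

The values of $\nu$ are units, so the linear forms $\log|\nu'|$ on $\RR^k$ add up to zero. If $K$ is their common kernel, it follows that
\[
\max_{\nu'}\log|\nu'(n)|\ge c\operatorname{dist}(n,K).
\]
The logarithmic embedding of the units has discrete image, so $K$ is rational. By Kronecker's theorem and neatness, $K\cap\ZZ^k=\ker\nu$.

We claim that $K$ has codimension at least $2$. The joint eigenspaces of the $\nu'$ span a rational subspace. Choose an integer vector $m'\neq0$ in it. This vector is fixed by $\ker\nu$. Take $n_1$ with $\nu(n_1)\ne1$. Then ${}^tA^{n_1}-I$ is invertible on the subspace, so $m'=({}^tA^{n_1}-I)m''$ with $m''$ fixed by $S_{m'}$. For $\alpha\in\mathcal Z$ and $n\in S_{m'}$, \eqref{eq:comm} gives
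\[
\langle m',\alpha(n)\rangle=\langle m'',(A^n-I)\alpha(n_1)\rangle=0 .
\]
Since $A$ is unlocked, $\rk(m')\ge2$, which proves the claim.

Choose $\be_i,\be_j$ linearly independent modulo $K$, and apply \eqref{eq:comp} to the conjugates $\nu'$.
\end{proof}

\subsection{Frequencies in $V_0$}
On $V_0$ set $X_t=\sum_it_i\log B^{\be_i}$ for $t\in\RR^k$. These are commuting nilpotent maps. The formula $t\cdot x=e^{X_t}x$ extends the dual action to $\RR^k$. The stabilizer of $m\in V_0\cap\ZZ^d$ in $\RR^k$ is the subspace $\{t:X_tm=0\}$, of codimension $\rk(m)$.

For $w\in\ZZ^k$, the vectors $X_w^jm$ are rational with bounded denominators. So each of them is zero or has norm at least $c$. Suppose that $X_wm\ne0$, and let $j\geq1$ be maximal with $X_w^jm\ne0$. Then $X_w^{j-1}(tw\cdot m)=X_w^{j-1}m+tX_w^jm$, and therefore
\begin{equation}\label{eq:time}
|t|\le C|w|^d\big(|m|+|tw\cdot m|\big),\qquad t\in\RR .
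\end{equation}

The \emph{degree} of $m$ is the largest $D$ for which the homogeneous polynomial
\[
Q(t)=X_t^Dm
\]
is not identically zero. By polarization, every product of $D+1$ of the $X_t$ kills $m$. Hence the values of $Q$ are fixed vectors, and $Q$ does not change when $m$ moves in its $\RR^k$-orbit.

\begin{lemma}\label{le:power}
Suppose that $D\ge1$ and $Q(t)=Q_0(t)z$, where $Q_0$ is scalar and $z\in\ZZ^d\setminus\{0\}$. Then $Q_0$ is a constant multiple of $\ell^D$ for a nonzero linear form $\ell$.
\end{lemma}

\begin{proof}
The vector $z$ is fixed. Since $A$ is unlocked, there is $\alpha\in\mathcal Z$ for which $\ell(n)=-\langle z,\alpha(n)\rangle$ is a nonzero linear form.

Consider the space of affine functions on $\RR^d$ with linear part in $V_0$. The group $\ZZ^k$ acts on it by composition with the inverses of the commuting maps $x\mapsto A^nx+\alpha(n)$. This action is unipotent. Its logarithms $\tilde X_t$ commute, kill the constants, and induce $X_t$ on $V_0$. They send $\langle z,\cdot\rangle$ to the constant $\ell(t)$. For $\tilde m=\langle m,\cdot\rangle$ we therefore have
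\[
\tilde X_w\tilde X_t^D\tilde m=\ell(w)Q_0(t),\qquad\tilde X_t^{D+1}\tilde m=\ell(t)Q_0(t).
\]
Differentiate the second identity in a direction $w\in\ker\ell$. By the first identity, the result is $0=\ell\,\partial_wQ_0$. So $Q_0$ is constant along $\ker\ell$, and it is homogeneous of degree $D$.
\end{proof}

\section{Explicit calculations on dual orbits}

\subsection{One unipotent generator}

\begin{lemma}\label{le:one}
Let $Y$ be nilpotent, and suppose that $P(t)=e^{tY}x$ has degree $D\ge1$ and leading coefficient $\bc$. Assume $\norm Y\le C_0$ and $|\bc|\ge C_0^{-1}$. Let $a<0<b$ and $L=b-a\ge1$, and suppose that $|P(a)|,|P(b)|\le R$. The following hold with constants depending only on $C_0$ and $D$.
\begin{enumerate}
\item If $D=2p+1$, then $|x|\le CR^{2-1/(p+1)}$.
\item If $D=2p$, then $|\bc|L^p\le CR$, and
\begin{align}
x&=(ab)^p\,\bc+O(R^{2-1/p}),\label{eq:c0}\\
\frac{Y^{D-1}x}{(D-1)!}&=-p(a+b)\,\bc+O(RL^{-p}),\label{eq:c1}\\
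\frac{Y^{D-2}x}{(D-2)!}&=\Big(p\,ab+\binom p2(a+b)^2\Big)\bc+O(RL^{1-p}).\label{eq:c2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P^{(i)}=Y^iP$, all derivatives of $P$ at $a$ and $b$ are $O(R)$. Let $E$ be any polynomial of degree at most $2j+1$ whose derivatives of order at most $j$ at $a$ and $b$ are $O(R)$. Rescaling $[a,b]$ to $[0,1]$ and using Hermite interpolation gives
\begin{equation}\label{eq:herm}
|E^{(i)}(t)|\le CRL^{j-i},\qquad t\in[a,b],\ i\ge0 .
\end{equation}

If $D=2p+1$, take $E=P$ and $j=p$. The case $i=D$ gives $L^{p+1}\le CR$. The case $i=0$ then gives $|x|\le CRL^p\le CR^{2-1/(p+1)}$.

If $D=2p$, take $E=P-(t-a)^p(t-b)^p\bc$ and $j=p-1$. Then $p!\,L^p\bc=P^{(p)}(b)-E^{(p)}(b)=O(R)$. In particular $RL^{p-1}\le CR^{2-1/p}$. The three expansions now follow from \eqref{eq:herm} at $t=0$ with $i=0$, $D-1$ and $D-2$.
\end{proof}

So one generator always has a half orbit that stays above $c|x|^{1/2}$. The polynomial $t^2-N^2$ and its derivatives show that this exponent is sharp. With several generators it can be improved.

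\subsection{Several unipotent generators}

\begin{lemma}\label{le:main}
Let $m\in V_0\cap\ZZ^d$ have $\rk(m)\ge2$, and suppose that $M=|m|$ is larger than a constant depending only on $A$. Then there are $t_*\in\RR^k$ and $u\in\ZZ^k$, with $|t_*|+|u|\le CM^C$ and $X_um\ne0$, such that
\[
|t\cdot m|\ge M^\beta\qquad\text{for all }t\in[0,t_*]\cup(t_*+\RR_{\ge0}\,u).
\]
\end{lemma}

\begin{proof}
Set $R=M^\beta$. Let $D$ and $Q$ be as in Section 3.2, so that $1\le D\le d$. Let $\mathcal U$ be the set of $u\in\{0,\dots,d\}^k$ with $Q(u)\ne0$. By interpolation, the vectors $\bc_u=Q(u)/D!$, $u\in\mathcal U$, span the same space as all the values of $Q$.

Let $x\in\RR^k\cdot m$ satisfy $M/2\le|x|\le M$. We say that $u\in\mathcal U$ is \emph{blocked} at $x$ if there are $a<0<b$ with $|au\cdot x|\le R$ and $|bu\cdot x|\le R$. If some $u$ is not blocked at $m$, the lemma holds with $t_*=0$ and one of $\pm u$. So assume that every $u\in\mathcal U$ is blocked at $m$.

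\smallskip
\noindent\emph{Step 1. Blocked directions.}
Suppose that $u$ is blocked at $x$. For large $M$ we have $L=b-a\ge1$, so Lemma \ref{le:one} applies with $Y=X_u$ and $\bc=\bc_u$. Since $\beta(2-1/d)<1$, the degree cannot be odd. Write $D=2p$. Then $\eta\le1/(20p)$, and \eqref{eq:c0} gives
\begin{equation}\label{eq:near}
x=(ab)^p\,\bc_u+O\big(M^{1-1/(4p)}\big).
\end{equation}
It follows that $|\bc_u|L^{2p}\ge M/3$. Together with $|\bc_u|L^p\le CR$, this gives $L^p\ge cM/R$. Hence
\begin{equation}\label{eq:sizes}
|\bc_u|\le CRL^{-p}\le CM^{2\eta},\qquad L\le CM^{\beta/p},\qquad|ab|\ge cM^{(1-2\eta)/p}.
\end{equation}

\smallskip
\noindent\emph{Step 2. The leading form is a pure power.}
By \eqref{eq:near} with $x=m$, each $\bc_u$ makes an angle $O(M^{-1/(4p)})$ with the line $\RR m$. For $u,u'\in\mathcal U$ we deduce from \eqref{eq:sizes} that
\[
|\bc_u\wedge\bc_{u'}|\le CM^{4\eta-1/(4p)}\le CM^{-1/(20p)}.
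\]
The left side is the norm of a rational vector with bounded denominators, so it is zero for large $M$. Thus $Q$ takes values in a rational line. By Lemma \ref{le:power}, $Q=\ell^Dz$ for a nonzero linear form $\ell$ and a nonzero real vector $z$.

Fix $u\in\mathcal U$. The hyperplane $\ker\ell$ is the kernel of the map $w\mapsto X_wX_u^{D-1}m$, whose entries are $O(M)$ and have bounded denominators. So it is spanned by integer vectors of norm $O(M)$. Since $\rk(m)\ge2$, one of these vectors, say $w$, satisfies $X_wm\ne0$. As $Q(u+tw)$ does not depend on $t$,
\begin{equation}\label{eq:kill}
X_wX_u^{D-1}m=0,\qquad X_w^2X_u^{D-2}m=0 .
\end{equation}

\smallskip
\noindent\emph{Step 3. Moving along $w$.}
Choose a linear functional $\xi$ with $\xi(\bc_u)=1$ and $\norm\xi\le C$. After replacing $w$ by $-w$ if necessary, $\xi(X_wX_u^{D-2}m)\le0$.

If $|tw\cdot m|\ge M/2$ for all $t\ge0$, the lemma holds with $t_*=0$ and the direction $w$. Otherwise, let $t_0>0$ be the first time at which $x'=t_0w\cdot m$ has norm $M/2$. By \eqref{eq:time}, $|t_0w|\le CM^C$. We claim that $u$ is not blocked at $x'$. The lemma then holds with $t_*=t_0w$ and one of $\pm u$.

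Suppose that $u$ is blocked at $x'$ with parameters $a',b'$, and let $a,b$ be its parameters at $m$. By \eqref{eq:kill},
\[
X_u^{D-1}x'=X_u^{D-1}m,\qquad\xi(X_u^{D-2}x')\le\xi(X_u^{D-2}m).
\]
The bounds \eqref{eq:sizes} hold at both points. So \eqref{eq:c1} gives $|(a'+b')-(a+b)|\le CM^{2\eta}$, and then \eqref{eq:c2} gives
\[
a'b'\le ab+CM^{2\eta+\beta/p}.
\]
Now $2\eta+\beta/p<(1-2\eta)/p$, because $(3+2p)\eta<1/2$. By \eqref{eq:sizes}, the error term is therefore $o(|ab|)$ as $M\to\infty$. Since $ab<0$, we get $|a'b'|\ge(1-o(1))|ab|$. By \eqref{eq:near} at both points, $|x'|\ge(1-o(1))M$. This contradicts $|x'|=M/2$.
\end{proof}

\subsection{Paths in an orbit}
A \emph{lattice path} is a finite sequence in $\ZZ^k$ with increments in $\{\pm\be_1,\dots,\pm\be_k\}$. Given an orbit, we put $\cN(n)=1+|n|$ if it lies in $V_0$, and $\cN(n)=e^{|n|}$ otherwise. In both cases $|n\cdot m|\le C\cN(n)^C|m|$ on the orbit.

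\begin{proposition}\label{pr:path}
For every orbit of rank at least $2$ there is a generator $\be_i$ such that the following hold for all $m$ in the orbit.
\begin{enumerate}
\item The points $m_j=j\be_i\cdot m$, $j\ge0$, are distinct, and $\cN(j\be_i)\le C(|m|\,|m_j|)^C$.
\item There is a lattice path $0=n_0,\dots,n_J$ with $J\le C|m|^C$ such that
\[
\cN(n_j)\le C|m|^C,\qquad|n_j\cdot m|\ge c|m|^\beta\qquad(0\le j\le J),
\]
and such that $|(n_J+l\be_i)\cdot m|>|m|$ for all $l\in\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $M=|m|$. Suppose first that $m\notin V_0$, and take $\be_i,\be_j$ from Lemma \ref{le:hyp}. Part (1) follows from \eqref{eq:hyp}. Also, there is an integer $T\le C\log(2+M)$ such that $|(x\be_i+y\be_j)\cdot m|>M$ whenever $|x|+|y|\ge T$. Choose $\nu$ with $|p_\nu m|\ge cM$, and choose $v=\pm\be_i$ with $|\nu(v)|\ge1$. Go straight from $0$ to $Tv$, and then to $Tv+T\be_j$. By \eqref{eq:comp}, the norm on the first leg is at least $c(1+T)^{-d}M\ge cM^\beta$. The remaining assertions follow from the choice of $T$.

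Now let $m\in V_0$. Choose $\be_i$ outside $S=\{t:X_tm=0\}$, a subspace that depends only on the orbit. Part (1) follows from \eqref{eq:time}.

For (2), take $t_*$ and $u$ from Lemma \ref{le:main}. If $M$ is bounded, take $t_*=0$ and $u=\be_i$ instead, and adjust $c$. Let $n_*$ be a lattice point nearest to $t_*$. Moving $t$ by a bounded amount changes $|t\cdot m|$ by a bounded factor. So $|t\cdot m|\ge cM^\beta$ on the broken line from $0$ through $t_*$ to $n_*$, and on the ray $n_*+\RR_{\ge0}\,u$.

The subspaces $S+\RR u$ and $S+\RR\be_i$ are proper. Hence some $v$, which is a generator or a sum of two generators, lies in neither. The map $(x,y)\mapsto(n_*+xu+yv)\cdot m$ is then injective on $\ZZ^2$. At most $(2M+1)^d$ integer vectors have norm at most $M$. So there is an integer $0\le x\le(2M+1)^d$ such that
\[
|(n_*+xu+yv)\cdot m|>M\qquad\text{for all }y\in\ZZ .
\]
In the same way, there is an integer $0\le y\le(2M+1)^d$ such that $|(n_*+xu+yv+l\be_i)\cdot m|>M$ for all $l\in\ZZ$.

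The broken line through $0$, $t_*$, $n_*$, $n_*+xu$ and $n_*+xu+yv$ has length at most $CM^C$. Follow it, within bounded distance, by a lattice path with the same endpoints.
\end{proof}

\section{Estimates for solutions of the cocycle equation}

In this section $\rho$ is Diophantine. The operators $\cL_i$ act on formal Fourier series by \eqref{eq:fourier}.

\subsection{Formal solutions}

\begin{proposition}\label{pr:formal}
There is an integer $\sigma\ge1$ with the following property. For every smooth tuple $f$, not necessarily a cocycle, there is a formal series $h$ with $\hat h(0)=0$ such that, for all $m\ne0$, $1\le l\le k$ and $s\ge\sigma$,
\begin{align}
|\hat h(m)|&\le C|m|^\sigma\norm f_\sigma,\label{eq:i}\\
|\hat f_l(m)-\widehat{\cL_lh}(m)|&\le C|m|^\sigma\norm{\cK f}_\sigma,\label{eq:ii}\\
|\hat h(m)|&\le C|m|^\sigma\norm{\cK f}_\sigma+C_s|m|^{\sigma-\beta s}\norm f_s.\label{eq:iii}
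\end{align}
Moreover, if $g$ is smooth and every $\cL_lg$ is constant, then $g$ is constant.
\end{proposition}

\begin{proof}
Define
\[
T(n)u=A^{-n}u\circ\rho(n),\qquad\nabla_i=T(\be_i)-I,\qquad\omega_i=A_i^{-1}f_i .
\]
Then $T$ is a representation of $\ZZ^k$ and $\nabla_i=A_i^{-1}\cL_i$. Set
\[
\phi_{il}=\nabla_l\omega_i-\nabla_i\omega_l=A_i^{-1}A_l^{-1}(\cK f)_{il}.
\]
We must estimate $h$ and $\cE_l=\omega_l-\nabla_lh$.

Let $E_\lambda\subset\CC^d$ be the generalized eigenspace of $A$ for $\lambda$. The operators $T(n)$ preserve the space of $E_\lambda$-valued series supported on a given nonzero orbit $\mathcal O$. We treat each pair $(\mathcal O,\lambda)$ separately, with uniform constants. We use throughout that $|\hat u(m)|\le C_s|m|^{-s}\norm u_s$.

\smallskip
\noindent\emph{Case 1: $\mathcal O\subset V_0$, and $|\lambda(\be_i)|\ne1$ for some $i$.}
For the norm $\sup_m|m|^s|\hat u(m)|$, the operator $T(j\be_i)$ has norm at most $C_s|\lambda(\be_i)|^{-j}(1+|j|)^{d(s+1)}$. So one of the two Neumann series for $\nabla_i^{-1}$ converges in all these norms. Put $h=\nabla_i^{-1}\omega_i$. Then $\cE_l=-\nabla_i^{-1}\phi_{il}$, and all three estimates follow.

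\smallskip
\noindent\emph{Case 2: $\mathcal O\subset V_0$ has rank at most $1$, and $|\lambda|\equiv1$.}
Take $n$ from \eqref{eq:dioph}, applied to a point of $\mathcal O$ of least norm. Then \eqref{eq:dioph} holds with this $n$ at every $m\in\mathcal O$. The operator $T(n)-I$ acts on each coefficient by the matrix $\chi_m(n)A^{-n}-I$. On $E_\lambda$ this is a scalar of modulus at least $\gamma|m|^{-\tau}$ plus a nilpotent matrix of norm at most $C|m|^C$. So its inverse has norm at most $C|m|^C$.

Choose a lattice path from $0$ to $n$, of length $O(|n|)$, within bounded distance of the segment $[0,n]$. Telescoping gives
\[
T(n)-I=\sum_j\epsilon_jT(n_j)\nabla_{i_j},
\]
where $\epsilon_j=\pm1$ and the $n_j$ lie on the path. Put
\[
h=(T(n)-I)^{-1}\sum_j\epsilon_jT(n_j)\omega_{i_j}.
\]
Then
\[
\cE_l=-(T(n)-I)^{-1}\sum_j\epsilon_jT(n_j)\phi_{i_jl}.
\]
Since $X_nm=0$, each $|n_j\cdot m|$ is comparable to $|m|$. Hence $|\hat h(m)|\le C_s|m|^{C-s}\norm f_s$ and $|\hat\cE_l(m)|\le C|m|^C\norm{\cK f}_0$.

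\smallskip
\noindent\emph{Case 3: all remaining pairs.}
By Lemma \ref{le:hyp}, the orbit has rank at least $2$. Either $\mathcal O\not\subset V_0$ or $|\lambda|\equiv1$, so $\norm{A^{\pm n}|_{E_\lambda}}\le C\cN(n)^C$. Take $\be_i$ from Proposition \ref{pr:path}, and set
\[
\mathcal Ru=\sum_{j\ge0}T(j\be_i)u .
\]
By part (1) of that proposition, for smooth $u$ and all $s\ge C$,
\begin{equation}\label{eq:ray}
|\widehat{\mathcal Ru}(m)|\le C|m|^C\sum_{j\geq0}|m_j|^C|\hat u(m_j)|\le C_s|m|^C\Big(\min_{j\ge0}|m_j|\Big)^{C-s}\norm u_s .
\end{equation}
Put $h=-\mathcal R\omega_i$. Since $\mathcal R\nabla_i=-I$ on smooth functions, we have $\cE_l=\mathcal R\phi_{il}$. Thus \eqref{eq:ray} gives, for a fixed $\sigma_1$,
\[
|\hat h(m)|\le C|m|^C\norm f_{\sigma_1},\qquad|\hat\cE_l(m)|\le C|m|^C\norm{\cK f}_{\sigma_1}.
\]

To prove \eqref{eq:iii}, telescope along the path of Proposition \ref{pr:path}(2). This expresses $T(n_J)h-h$ as a sum of $J$ terms of the form $\pm T(n_j)(\omega_l-\cE_l)$. Therefore
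\[
|\hat h(m)|\le C|m|^C\Big(|\hat h(n_J\cdot m)|+\max_{j,l}|\hat\omega_l(n_j\cdot m)|+\max_{j,l}|\hat\cE_l(n_j\cdot m)|\Big).
\]
All frequencies on the right have norm between $c|m|^\beta$ and $C|m|^C$. By \eqref{eq:ray} and the last property of the path, the first term is at most $C_s|m|^{C-s}\norm f_s$. The second is at most $C_s|m|^{-\beta s}\norm f_s$. The third is at most $C|m|^C\norm{\cK f}_{\sigma_1}$. This gives the three estimates for $\sigma$ large enough.

\smallskip
For the last assertion, the part of $g$ supported on a nonzero orbit is fixed by every $T(n)$. In Cases 1 and 2 we inverted an operator $T(n)-I$, and in Case 3 we have $g=-\mathcal R\nabla_ig$. So this part vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{th:cocycle}}
If $\cK f=0$, then \eqref{eq:ii} says that $\cL_lh=f_l-\hat f_l(0)$. Summing \eqref{eq:iii} over $m$ gives $\norm h_s\le C_{s'}\norm f_{s'}$ whenever $\beta s'\ge s+\sigma+d+1$. Uniqueness is the last assertion of Proposition \ref{pr:formal}, and it implies that $h$ is real. \qed

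\subsection{Truncation}
Set $r=\sigma+1$ and $b=r+\sigma+d+1$.

\begin{lemma}\label{le:trunc}
For every smooth tuple $f$ and every $N\ge1$ there is a real trigonometric polynomial $h$ such that
\begin{align*}
\norm h_s&\le C_sN^{s+b}\norm f_r&&(s\ge0),\\
\norm{f_l-\hat f_l(0)-\cL_lh}_r&\le CN^b\norm{\cK f}_\sigma+C_sN^{b-\beta s}\norm f_s&&(s\ge b).
\end{align*}
\end{lemma}

\begin{proof}
Restrict the series of Proposition \ref{pr:formal} to $|m|\le N$. The first bound follows from \eqref{eq:i}.

Let $C_0\ge1$ bound the norms of all $B^{\pm\be_l}$. At frequencies $0<|m|\le N/C_0$, the truncation does not change $\widehat{\cL_lh}(m)$, and we use \eqref{eq:ii}. At frequencies $|m|>N/C_0$, the function $f_l$ contributes at most $C_sN^{r+d+1-s}\norm f_s$ to the $C^r$ norm. At these frequencies $\cL_lh$ involves only coefficients $\hat h(m')$ with $N/C_0^2<|m'|\le N$, and we use \eqref{eq:iii}. Finally, we replace $h$ by its real part.
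\end{proof}

\section{Proof of Theorem \ref{th:kam}}

We use the standard estimates for composition and inversion, see \cite{H}. Let $s\ge1$, and let $G=G_0+g$, where $G_0$ is a fixed affine map and $\norm g_1\le1$. Then
\[
\norm{u\circ G}_s\le C_s(\norm u_s+\norm u_1\norm g_s).
\]
If also $\norm g_s\le1$, then $\norm{u\circ G-u\circ G_0}_s\le C_s\norm u_{s+1}\norm g_s$. If $\norm h_1$ is small, then $\norm{(\Id-h)^{-1}-\Id}_s\le C_s\norm h_s$.

Until Section 6.3 we assume that $A$ is neat.

\subsection{One step of the iteration}
Let $F_i=\rho_i+f_i$ commute and satisfy \eqref{eq:mean}, with $\norm f_r$ small. The commutation relations give
\[
(\cK f)_{ij}=(f_j\circ F_i-f_j\circ\rho_i)-(f_i\circ F_j-f_i\circ\rho_j).
\]
Hence $\norm{\cK f}_\sigma\le C\norm f_r^2$.

Take $h$ from Lemma \ref{le:trunc}, and subtract a constant from it so that $\int h\,d\mu=0$. Put $b_1=b+r+1$, and suppose that $N^{b_1}\norm f_r$ is small. Then $\norm h_{r+1}$ is small and $G=\Id-h$ is a diffeomorphism. Write $GF_iG^{-1}=\rho_i+f_i'$. Then
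\begin{equation}\label{eq:new}
f_i'\circ G=f_i-h\circ F_i+A_ih=(f_i-\cL_ih)-(h\circ F_i-h\circ\rho_i).
\end{equation}
The middle expression has $\mu$-mean zero. So the new action satisfies \eqref{eq:mean} with the invariant measure $G_*\mu$.

By Lemma \ref{le:trunc}, the last expression in \eqref{eq:new} is a constant plus a term whose $C^r$ norm is at most $CN^{b_1}\norm f_r^2+C_sN^{b-\beta s}\norm f_s$. Since the total has $\mu$-mean zero, the constant obeys the same bound. We conclude that, for $s\ge b$,
\begin{align}
\norm{f'}_r&\le CN^{b_1}\norm f_r^2+C_sN^{b-\beta s}\norm f_s,\label{eq:low}\\
1+\norm{f'}_s&\le C_s\big(1+\norm f_s+N^{s+b}\big).\label{eq:high}
\end{align}

\subsection{Convergence}
Since $\beta>1/2$, we can choose $\kappa$ with $1/\beta<\kappa<2$. Put $\delta=\beta-1/\kappa>0$. Choose $a\geq2b_1$ and an integer $r_0\ge b$ such that
\[
(2-\kappa)a\ge b_1+1,\qquad\delta r_0\ge2b+2+\kappa a .
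\]
We may assume $f\neq0$. Set $N_0=\norm f_{r_0}^{-1/a}$, which is large when $\varepsilon$ is small, and set $N_j=N_0^{\kappa^j}$ for $j\ge-1$. Starting from $f^{(0)}=f$, apply the step above with $N=N_j$ to obtain $h_j$ and $f^{(j+1)}$. Write $\varepsilon_j=\norm{f^{(j)}}_r$. We claim that
\begin{equation}\label{eq:ind}
\varepsilon_j\le N_j^{-a},\qquad1+\norm{f^{(j)}}_{r_0}\le N_{j-1}^{r_0+b+1}.
\end{equation}
This is clear for $j=0$. If it holds for $j$, then $N_j^{b_1}\varepsilon_j$ is small and the step applies. By \eqref{eq:low},
\[
\varepsilon_{j+1}\le CN_j^{b_1-2a}+CN_j^{2b+1-\delta r_0}\le CN_j^{-1}N_{j+1}^{-a}.
\]
Together with \eqref{eq:high}, this gives \eqref{eq:ind} for $j+1$, provided that $N_0$ is large.

Now fix any $s\ge b$. Since $N_j/N_{j-1}\to\infty$, \eqref{eq:high} shows that $1+\norm{f^{(j)}}_s\le K_sN_{j-1}^{s+b+1}$, where $K_s$ depends on $f$ but not on $j$. So \eqref{eq:low} becomes
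\[
\varepsilon_{j+1}\le CN_j^{b_1}\varepsilon_j^2+K_s'N_j^{2b+1-\delta s}.
\]
Suppose that $\varepsilon_j=O(N_j^{-a'})$ for some $a'\ge a$. Taking $s$ large, we get $\varepsilon_j=O(N_j^{-a''})$ with
\[
a''=(2a'-b_1)/\kappa\ge a'+1/\kappa .
\]
Thus $\varepsilon_j$ decays faster than every power of $N_j$. By Lemma \ref{le:trunc}, $\sum_j\norm{h_j}_s<\infty$ for every $s$. Moreover,
\[
\sum_j\norm{h_j}_1\le C\sum_jN_j^{b+1-a}\le C\norm f_{r_0}^{1/2}.
\]

The maps $H_j=(\Id-h_{j-1})\circ\dots\circ(\Id-h_0)$ therefore stay $C^1$-close to the identity, and they satisfy
\[
\norm{H_{j+1}-H_j}_s\le C_s\norm{h_j}_s(1+\norm{H_j-\Id}_s).
\]
So they converge in $C^\infty$ to a diffeomorphism $H$, with $HF_i=\rho_iH$ and $\norm{H-\Id}_1\le C\norm f_{r_0}^{1/2}$. The normalization of the $h_j$ gives $\int(H-\Id)\,d\mu=0$.

\subsection{General linear parts}
We have
\[
F_i^q=\rho_i^q+\sum_{j=0}^{q-1}A_i^{q-1-j}f_i\circ F_i^j .
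\]
So the restriction of the perturbed action to $q\ZZ^k$ is small and satisfies \eqref{eq:mean}. The neat case gives a conjugacy $H$ for this restriction, with $\int(H-\Id)\,d\mu=0$.

Write $HF_iH^{-1}=\rho_i+g_i$. As in \eqref{eq:new}, $g_i$ has mean zero for $H_*\mu$. Since $\rho_i+g_i$ commutes with $\rho(q\ZZ^k)$, the function $g_i\circ\rho(n)-A^ng_i$ is constant for every $n\in q\ZZ^k$. By Proposition \ref{pr:formal} for the restricted action, $g_i$ is constant. Hence $g_i=0$.

Finally, let $\mu$ be Lebesgue measure. The density of $H_*\mu$ is smooth and $\rho$-invariant. By \eqref{eq:fourier}, its Fourier coefficients vanish on infinite orbits. On finite nonzero orbits they vanish by \eqref{eq:dioph} with $\lambda=1$. So $H_*\mu=\mu$. \qed

\section{Proof of Theorem \ref{th:dich}}

Suppose that $A$ is locked, with witness $m$, and let $j=[\mathcal T:\mathcal T^0]$. For every $\alpha\in\mathcal T$ we have $j\alpha\in\mathcal T^0$, so $\chi_{jm}$ is trivial on $S_m$. The orbit of $jm$ generates an invariant subgroup of $\ZZ^d$. Its dual is a quotient torus on which $S_m$ acts trivially. If $\rk(m)=0$, the induced group is finite. If $\rk(m)=1$, it is virtually cyclic with infinite linear part. This proves (1).

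Suppose that $A$ is unlocked, and let $m\ne0$ have $\rk(m)\le1$. By Lemma \ref{le:hyp} for the restriction to $q\ZZ^k$, the vector $m$ lies in the corresponding space $V_0$. So the real span of $S_m$ is the kernel of $t\mapsto X_tm$. This map has rank at most one, and its entries are $O(|m|)$ with bounded denominators. Its kernel is therefore spanned by vectors of $S_m\cap q\ZZ^k$ of norm $O(|m|)$.

Since $A$ is unlocked, one of these vectors, say $n$, has $\langle m,\alpha(n)\rangle\ne0$ for some $\alpha\in\mathcal Z$. Then $\alpha\mapsto\chi_m(n)$ is a character of $\mathcal T$ that is nontrivial on $\mathcal T^0$, so it is uniformly distributed on the circle. For each $\lambda\in\Lambda$, the set where $|\chi_m(n)-\lambda(n)|<\gamma|m|^{-d-1}$ has measure at most $C\gamma|m|^{-d-1}$. Summing over $m$ and $\lambda$ and letting $\gamma\to0$, we see that almost every action is Diophantine. By Theorem \ref{th:kam} it is KAM rigid.

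If $\rho$ has a degenerate factor, then some $m\neq0$ with $\rk(m)\le1$ has $\chi_m$ trivial on a subgroup of finite index in $S_m$. A multiple of $m$ then violates \eqref{eq:dioph} with $\lambda=1$. This completes the proof of (2). \qed

\section{Proof of Theorem \ref{th:lower}}

\subsection{The linear part}
Put $W=x^2+y^2$. In the space of polynomials in $x,y$ modulo constants, let $\Gamma\cong\ZZ^8$ be the lattice with basis
\[
W^2,\quad xW,\quad yW,\quad x^2,\quad xy,\quad y^2,\quad x,\quad y .
\]
It is invariant under the translations $n\cdot P=P(\,\cdot+n)$, $n\in\ZZ^2$. We take this as the dual action of a linear part $A'$ on $\TT^8$, and we set $A=A'\oplus1$. Here $X_t$ is the directional derivative $\partial_t$. For $n\neq0$ the polynomial $\partial_n^3W^2$ is not constant, so $A^n$ has step $4$. Note that $|n\cdot P|$ is comparable to the largest partial derivative of $P$ at $n$ of order between $1$ and $4$.

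\begin{lemma}
The linear part $A$ is unlocked.
\end{lemma}

\begin{proof}
Consider a nonzero frequency of rank at most $1$. If its last coordinate is nonzero, a translation in the last variable gives a nonzero phase on its stabilizer. So it suffices to treat $A'$.

Let $\Phi_1,\Phi_2$ be linear functionals on $\Gamma\otimes\RR$ with $\Phi_1\partial_y=\Phi_2\partial_x$. Then the operators $(P,c)\mapsto(X_{\be_i}P,\Phi_iP)$ on affine functions commute. As in Lemma \ref{le:power}, their exponentials come from some $\alpha\in\mathcal Z$, and
\[
\langle P,\alpha(n)\rangle=-(n_1\Phi_1P+n_2\Phi_2P),\qquad n\in S_P .
\]
A check on the basis shows that the following three pairs $(\Phi_1P,\Phi_2P)$ satisfy the condition:
\[
\big(P_x(0),P_y(0)\big),\qquad\big((P_{yy}-3P_{xx})(0),\,0\big),\qquad\big(0,\,(P_{xx}-3P_{yy})(0)\big).
\]

Let $P\ne0$ have a stabilizer containing some $n\neq0$, so that $\partial_nP$ is constant. The top homogeneous part of $P$ cannot be a nonzero multiple of $W$, so $P$ has degree at most $2$. Thus $P$ is $c(n_2x-n_1y)^2$ plus a linear form. If $c=0$, then $S_P=\ZZ^2$ and the first pair gives a nonzero phase. If $c\ne0$, the other two pairs give the phases
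\[
-2cn_1(n_1^2-3n_2^2)\qquad\text{and}\qquad-2cn_2(n_2^2-3n_1^2),
\]
which do not both vanish.
\end{proof}

\subsection{The test functions}
Any affine action $\rho$ with linear part $A$ is the product of an affine action $\rho'$ on $\TT^8$ and an action by rotations on $\TT$. For a large even integer $N$, let
\[
P_N=(W-N^2)^2\in\Gamma .
\]
Its gradient at $n$ is $4(|n|^2-N^2)n$. Its higher derivatives are $O(N^2)$ for $|n|\le N+1$. Consequently
\begin{equation}\label{eq:circle}
|n\cdot P_N|\le CN^2\quad\text{if }\big||n|-N\big|\le1,\qquad\quad|n_*\cdot P_N|\ge cN^3,
\end{equation}
where $n_*=(N/2,0)$.

Let $e_N$ be the character of $\TT^8$ with frequency $P_N$, and put
\[
u=\operatorname{Re}\sum_{|n|\le N}e_N\circ\rho'(-n).
\]
The term indexed by $n$ has frequency $n\cdot P_N$. These frequencies and their negatives are all distinct, so $|\hat u(n_*\cdot P_N)|=1/2$. In $u\circ\rho_i'-u$ all terms cancel, except for $O(N)$ terms with $\big||n|-N\big|\le1$. By \eqref{eq:circle},
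\[
\norm{u\circ\rho_i'-u}_r\le C_rN^{2r+1}.
\]

Set $t=\varepsilon/(C_rN^{2r+1})$, and define on $\TT^8\times\TT$
\[
F_i(\mathbf x,\vartheta)=\rho_i(\mathbf x,\vartheta)+\big(0,\ t(u\circ\rho_i'-u)(\mathbf x)\big).
\]
These maps preserve volume, and the perturbation has mean zero and $C^r$ norm at most $\varepsilon$. The map $(\mathbf x,\vartheta)\mapsto(\mathbf x,\vartheta-tu(\mathbf x))$ conjugates them to $\rho$.

Let $H=\Id+h$ be any smooth conjugacy, and let $\bar h(\mathbf x)$ be the average over $\vartheta$ of the last component of $h$. Averaging the last component of $HF_i=\rho_iH$ shows that
\[
(\bar h+tu)\circ\rho_i'-(\bar h+tu)
\]
is constant for $i=1,2$. By \eqref{eq:fourier}, the Fourier coefficients of $\bar h+tu$ have constant modulus on the infinite orbit of $P_N$, so they vanish there. Hence the coefficient of $\bar h$ at $n_*\cdot P_N$ has modulus $t/2$. By \eqref{eq:circle},
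\[
\norm h_s\ge c_s\,tN^{3s}=c_{r,s}\,\varepsilon N^{3s-2r-1},
\]
which exceeds $K$ for large $N$. \qed

\end{document}
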